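\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}
\newcommand{\fg}{\mathsf{g}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Real}{Re}

\title{Neumann traces up to edges and corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$ be a curvilinear polyhedron with $C^{1,1}$ faces, not necessarily convex. We prove that normalized Neumann eigenfunctions and spectral clusters of frequency $\lambda$ are $O(\lambda^{1/3})$ in $L^2(\partial\Omega)$, and $O(\lambda^{1/4})$ if $\Omega$ is a polyhedron. Both powers are optimal for clusters. Thus Tataru's trace estimate for smooth boundaries holds without loss in the presence of edges and corners of any codimension. We deduce the optimal interior and boundary regularity of waves with $L^2$ Neumann data in such domains, and give an application to the gaps between Robin and Neumann eigenvalues.
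\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be bounded and open, and let $u$ solve
$$\begin{cases}(-\Delta-\lambda^2)u=0&\text{in }\Omega,\\ \partial_\nu u=0&\text{on }\partial\Omega,\\ \|u\|_{L^2(\Omega)}=1,\end{cases}$$
with $\lambda\geq1$. We ask how large $u$ can be on $\partial\Omega$ when the boundary has edges and corners. On any Lipschitz domain the elementary trace inequality gives
\begin{equation}\label{e:trivial}
\|u\|_{L^2(\partial\Omega)}\leq C\lambda^{1/2}.
\end{equation}
For smooth boundaries, Tataru \cite{Ta} proved that
\begin{equation}\label{e:tataru}
\|u\|_{L^2(\partial\Omega)}\leq C\lambda^{1/3},
\end{equation}
and whispering gallery modes on the disk attain this bound; see also Barnett--Hassell--Tacy \cite{BHT}. On interior hypersurfaces the corresponding power is $1/4$ \cite{BGT,Ta}.

The same question, asked for spectral clusters, is dual to that of the regularity of the solution of
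\begin{equation}\label{e:wave}
(\partial_t^2-\Delta)u=0\text{ in }(0,T)\times\Omega,\qquad \partial_\nu u=\varphi,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,
\end{equation}
when $\varphi\in L^2((0,T)\times\partial\Omega)$. The bound \eqref{e:trivial} corresponds to $u\in H^{1/2}$. Lasiecka--Triggiani \cite{LT1,LT2} obtained $H^{3/5-\e}$ for smooth domains and, by separation of variables, $H^{2/3}$ for balls and $H^{3/4-\e}$ for rectangular boxes. Tataru \cite{Ta} settled the smooth case: $u\in H^{2/3}$, and the trace of $u$ lies in $H^{1/3}$. For a flat boundary his exponents are $3/4$ and $1/2$.

These proofs use microlocal analysis along a smooth boundary or explicit eigenfunctions, and much less is known when there are corners. Christianson--Toth \cite{CT} considered a straight side $\Gamma$ of a convex, piecewise smooth planar domain. Under an admissibility condition on the rays reflected from the ends of $\Gamma$, they showed that
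\begin{equation}\label{e:CT}
\|u\|_{L^2(\Gamma)}\leq C_\e\lambda^{1/4+\e},
\end{equation}
and left open whether diffraction at the corners really causes a loss. They also report an unpublished argument of Blair, based on \cite{BFM}, which removes the $\e$ for polygons. For $n\geq3$ we know of no power improvement on \eqref{e:trivial} that is valid up to the edges and vertices of a general polyhedron.

\subsection{Results}

We determine the optimal powers in all dimensions. By a \emph{complex} of dimension $n$ we mean a finite simplicial complex all of whose maximal simplices have dimension $n$. These closed simplices are its \emph{cells}.

\begin{defin}\label{d:poly}
A \emph{polyhedron} is the interior of a finite union of closed $n$-simplices in $\R^n$. A bounded open set $\Omega=\operatorname{int}\overline\Omega$ is a \emph{curvilinear polyhedron} if each point of $\overline\Omega$ has a neighborhood in $\overline\Omega$ of the form $\Phi(K)$, where $K$ is a complex of dimension $n$ and $\Phi$ is injective and is a $C^{1,1}$ immersion on each cell.
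\end{defin}

Every domain that is locally $C^{1,1}$ diffeomorphic to a polyhedron is of this kind. Reentrant edges are allowed, and any number of faces may meet at a vertex. Let $L\geq0$ be the Neumann Laplacian, let $\gamma$ be the trace on $\partial\Omega$, and put
$$\Pi_\lambda=1_{[\lambda-1,\lambda+1]}(\sqrt L),\qquad \sigma=\begin{cases}1/3&\text{for a curvilinear polyhedron},\\ 1/4&\text{for a polyhedron}.\end{cases}$$

\begin{theorem}\label{t:cluster}
Let $\Omega\subset\R^n$ be a curvilinear polyhedron or a polyhedron. Then for $\lambda\geq1$,
$$\|\gamma\Pi_\lambda\|_{L^2(\Omega)\to L^2(\partial\Omega)}\leq C\lambda^\sigma.$$
\end{theorem}

\begin{theorem}\label{t:wave}
Suppose in addition that $\Omega$ is Lipschitz. Then the solution of \eqref{e:wave} satisfies
\begin{gather}
\|u\|_{C([0,T];H^{1-\sigma}(\Omega))}+\|\partial_tu\|_{C([0,T];H^{-\sigma}(\Omega))}\leq C_T\|\varphi\|_{L^2},\label{e:interior}\\
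\|\gamma u\|_{H^{1-2\sigma}((0,T)\times\partial\Omega)}\leq C_T\|\varphi\|_{L^2}.\label{e:boundary}
\end{gather}
\end{theorem}

In none of these three estimates can $1/3$ be lowered for the class of curvilinear polyhedra, and there is no polyhedron for which $1/4$ can be lowered.

Both theorems follow from an estimate for quasimodes on more general spaces. A \emph{Riemannian complex} is a complex $K$ with a Lipschitz Riemannian metric $g$ on each cell, such that any two cells induce the same metric on their common face (compare \cite{EF}). It is \emph{flat} if $g$ is constant on each cell. Let $\Sigma$ be the union of the faces of dimension $n-1$. The space $H^1(K)$ consists of the functions that are $H^1$ on each cell and have a single valued trace $\gamma u$ on each face of dimension $n-1$. In this setting $L$ denotes the self-adjoint operator of the form $\int_K|\nabla u|^2$ on $H^1(K)$.

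\begin{theorem}\label{t:general}
Let $K$ be a Riemannian complex and $\sigma=1/3$, or let $K$ be a flat complex and $\sigma=1/4$. Then for $1\leq w\leq\lambda$ and $u\in D(L)$,
\begin{equation}\label{e:main}
\|\gamma u\|_{L^2(\Sigma)}\leq C\lambda^{\sigma}w^{1/2-\sigma}\Big(\|u\|_{L^2}+\frac1{\lambda w}\|(L-\lambda^2)u\|_{L^2}\Big).
\end{equation}
\end{theorem}

\begin{corol}\label{c:domain}
The estimate \eqref{e:main} holds on the domains of Theorem \ref{t:cluster}, with $\partial\Omega$ in place of $\Sigma$.
\end{corol}

Theorem \ref{t:cluster} follows on taking $w=1$. The wider windows are what allow us to avoid a logarithmic loss in \eqref{e:boundary}.

Our next result concerns a single flat face of a curved domain. In the plane, \eqref{e:CT} holds with no $\e$, and neither convexity nor admissibility is needed. In higher dimensions its analog is false.

\begin{theorem}\label{t:face}
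\textup{(a)} Let $\Omega\subset\R^2$ be bounded by finitely many disjoint Jordan curves, each made of finitely many regular $C^{1,1}$ arcs meeting at interior angles in $(0,2\pi)$. If one of these arcs, $\Gamma$, is straight, then
$$\|\gamma\Pi_\lambda\|_{L^2(\Omega)\to L^2(\Gamma)}\leq C\lambda^{1/4}.$$

\textup{(b)} For every $n\geq3$ there is a convex curvilinear polyhedron with a flat face $\Gamma$, and a sequence of normalized Neumann eigenfunctions $u_m$ with frequencies $\lambda_m\to\infty$, such that $\|u_m\|_{L^2(\Gamma)}\geq c\lambda_m^{1/3}$.
\end{theorem}

\begin{remark}
Definition \ref{d:poly} excludes cusps, the tip of a circular cone, and general convex domains. We make no claim about these.
\end{remark}

We end with an application. For real $a\in L^\infty(\partial\Omega)$, let $E_1(a)\leq E_2(a)\leq\cdots$ be the eigenvalues of $-\Delta$ with the Robin condition $\partial_\nu u+au=0$, and write $E_j(0)=\lambda_j^2$. For constant $a>0$, Rudnick--Wigman--Yesha \cite{RWY} computed the mean value of the gaps $E_j(a)-E_j(0)$ on piecewise smooth domains. They bounded individual gaps by $C\lambda_j^{2/3}$ when the boundary is smooth. That assumption can now be dropped.

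\begin{theorem}\label{t:robin}
Let $\Omega$ be as in Theorem \ref{t:cluster}. There are $c,C>0$ such that if $\lambda_j\geq1$ and $\|a\|_{L^\infty}\leq c\lambda_j^{1-2\sigma}$, then
$$|E_j(a)-E_j(0)|\leq C\|a\|_{L^\infty}\lambda_j^{2\sigma}.$$
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{t:general}}

Let $u$ be a normalized eigenfunction and $\delta=\lambda^{-2/3}$. The bound $\lambda^{1/3}$ follows from the fundamental theorem of calculus once we know that
\begin{equation}\label{e:layer}
\frac1\delta\int_{d(x,\Sigma)<\delta}|\partial_\nu u|^2\leq C\lambda^2.
\end{equation}
We prove a form of \eqref{e:layer} with a multiplier $\nabla\psi\cdot\nabla+\frac12\Delta\psi$ of Morawetz type \cite{Mo}. Multipliers that depend on the frequency were used near planar corners in \cite{CT}. If $\nabla\psi$ is tangent to every face, there are no boundary terms and the singularities of $u$ at the edges play no role. We therefore need such a $\psi$ with bounded gradient, whose Hessian is bounded below everywhere and has size $\delta^{-1}$ in the normal direction near $\Sigma$. Similar requirements are met, for arrangements of subspaces, by the functions of Graf \cite{Gr} and Yafaev \cite{Ya} in $N$-body scattering. We borrow from them the use of a hierarchy of constants indexed by the strata.

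The obvious choice near a face is $(r^2+\delta^2)^{1/2}$, where $r$ is the distance to the face. Cutting this function off near an edge creates a negative Hessian as large as the inverse distance to the edge. We choose cutoffs that are homogeneous jointly in $\delta$ and in the variables normal to the edge. The negative part is then dominated by the Hessian of the function attached to the edge, and the errors can be passed down from face to face. Variable metrics are treated by freezing coefficients.

The bound $\lambda^{1/4}$ is proved by induction on the dimension of a tangent cone. On flat cones, \eqref{e:main} with $\sigma=1/4$ is invariant under dilation and under products with $\R^m$. The induction hypothesis thus applies on each dyadic shell around the apex, and a local energy estimate makes the sum over the shells converge.

\subsection{Organization of the paper}

Section \ref{s:prelim} contains a localization lemma and the multiplier identity. The function $\psi$ is built in Section \ref{s:psi} and used in Section \ref{s:curved} to treat $\sigma=1/3$. Section \ref{s:flat} treats $\sigma=1/4$ and Theorem \ref{t:face}(a). Theorem \ref{t:wave} is proved in Section \ref{s:wave}. The examples, including Theorem \ref{t:face}(b), are in Section \ref{s:optimal}, and Theorem \ref{t:robin} is proved in Section \ref{s:robin}.

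\section{The Laplacian on a Riemannian complex}\label{s:prelim}

\subsection{Basic notions}

Unmarked norms are $L^2$ norms, and gradients, divergences and integrals refer to $g$. Since $L$ is real, it suffices to prove trace estimates for real functions, and the lemmas of this section are stated for these.

We need some noncompact spaces. A \emph{cone} $\mathcal C$ of dimension $k\geq1$ is the infinite cone over a complex of dimension $k-1$, with constant metrics on the cells that agree on common faces. A \emph{model} is a product $\R^m\times\mathcal C$, $m\geq0$. We define $\Sigma$, $H^1$, $\gamma$ and $L$ on models as before. Consider a flat complex or a cone of dimension $k$, and a point in the relative interior of a face $F$ of dimension $m<k$. Splitting each adjacent cell orthogonally along $F$ identifies a neighborhood of this point isometrically with an open subset of $\R^m\times\mathcal C'$. Here $\mathcal C'$ is the cone over the link of $F$, and has dimension $k-m$.

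The trace inequality on each cell gives
\begin{equation}\label{e:elem}
\|\gamma u\|^2\leq C\|u\|(\|u\|+\|\nabla u\|).
\end{equation}
On a model, by scaling, $\|\gamma u\|^2\leq C\|u\|\|\nabla u\|$. For $0<w\leq\lambda$ we write
$$e(u)=|u|^2+\lambda^{-2}|\nabla u|^2,\qquad \|u\|_\lambda^2=\int e(u),\qquad N(u)=\|u\|+\frac{\|(L-\lambda^2)u\|}{\lambda w}.$$
Then $\|\gamma u\|\leq C\lambda^{1/2}\|u\|_\lambda$ for $\lambda\geq1$, and for all $\lambda>0$ on a model. Since $\|\nabla u\|^2=\lambda^2\|u\|^2+\la(L-\lambda^2)u,u\ra$, we also have
\begin{equation}\label{e:grad}
\|\nabla u\|\leq\lambda N(u),\qquad u\in D(L).
\end{equation}

Let $U$ be relatively open, $u\in H^1(U)$ and $f\in L^2(U)$. We say that $(L-\lambda^2)u=f$ \emph{in $U$} if
$$\mathcal E(u,v):=\int\la\nabla u,\nabla v\ra=\int(\lambda^2u+f)v$$
for all $v\in H^1(U)$ with compact support in $U$. The support of $v$ may meet $\Sigma$, so this includes the boundary conditions.

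\subsection{Localization}

\begin{lemma}\label{l:cutoff}
Consider a Riemannian complex with $\lambda\geq1$, or a model with $\lambda>0$. Suppose that \eqref{e:main} holds on this space for some $0<w\leq\lambda$. Let $(L-\lambda^2)u=f$ in $U$, and let $0\leq\zeta\leq1$ be Lipschitz and compactly supported in $U$, with $|\nabla\zeta|\leq bw$. Then
$$\|\gamma(\zeta u)\|^2\leq C\lambda^{2\sigma}w^{1-2\sigma}\int_U\big(e(u)+(\lambda w)^{-2}f^2\big),$$
where $C$ depends only on $b$ and on the constants in \eqref{e:main} and \eqref{e:elem}.
\end{lemma}

\begin{proof}
Call the last integral $I^2$. For $v\in H^1$,
$$\ell(v):=\mathcal E(\zeta u,v)-\lambda^2\int\zeta uv=\int\big(\zeta fv+u\la\nabla\zeta,\nabla v\ra-v\la\nabla\zeta,\nabla u\ra\big),$$
so $|\ell(v)|\leq C\lambda wI\|v\|_\lambda$. By the Riesz theorem there is $z\in H^1$ with $\mathcal E(z,v)+\lambda^2\int zv=\ell(v)$ and $\|z\|_\lambda\leq C(w/\lambda)I$. Then $\zeta u-z\in D(L)$ and $(L-\lambda^2)(\zeta u-z)=2\lambda^2z$. Hence $N(\zeta u-z)\leq CI$, and we apply \eqref{e:main} to $\zeta u-z$. Finally,
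$$\|\gamma z\|\leq C\lambda^{1/2}(w/\lambda)I\leq C\lambda^{1/2}(w/\lambda)^{1/2-\sigma}I.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:domain}, given Theorem \ref{t:general}]
Let $\Phi:K\to\overline\Omega$ be as in Definition \ref{d:poly}. Pulling back the Euclidean metric makes $K$ a Riemannian complex. For a polyhedron we use a triangulation of $\overline\Omega$, so that $K$ is flat.

Let $U\subset\Phi(K)$ be relatively open in $\overline\Omega$. Within $U$, an open face of dimension $n-1$ belongs either to two cells, and then lies in $\Omega$, or to one cell, and then lies in $\partial\Omega$. The faces of lower dimension have $(n-1)$-dimensional measure zero and so are removable for $H^1$. Thus $H^1(\Omega)$ and $H^1(K)$ have the same elements supported in $U$, and each $u$ in the domain of the Neumann Laplacian is a solution in $U$ in the sense above. Now apply Lemma \ref{l:cutoff} to the members of a fixed finite partition of unity on $\overline\Omega$, and use \eqref{e:grad}.
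\end{proof}

The same identification shows that \eqref{e:elem} holds on $\Omega$ and that $H^1(\Omega)$ is compactly embedded in $L^2(\Omega)$.

\subsection{A multiplier identity}

A vector field $X$ on a Riemannian complex is \emph{admissible} if it is Lipschitz on each cell and if, at each point of each face $F$, it is tangent to $F$ and has the same value in all cells containing $F$. We write $S_X(\xi)=\frac12(\mathcal L_Xg)(\xi,\xi)$. If $g$ is constant and $X=\nabla\psi$, then $S_X$ is the Hessian of $\psi$.

\begin{lemma}\label{l:identity}
Let $(L-\lambda^2)u=f$ in $U$. Let $X$ be admissible and $q$ be Lipschitz, both with compact support in $U$. Then
\begin{equation}\label{e:identity}
\int f\Big(Xu+\frac12qu\Big)=\int\Big(S_X(\nabla u)+\frac12(q-\dv X)(|\nabla u|^2-\lambda^2u^2)+\frac12u\la\nabla q,\nabla u\ra\Big).
\end{equation}
\end{lemma}

\begin{proof}
The function $Xu$ need not lie in $H^1$, so we use difference quotients. The flow $\Phi_s$ of $X$ preserves every face, is bi-Lipschitz on each cell, and is consistent on common faces. Hence $u_s=u\circ\Phi_s\in H^1(U)$, the difference $u_s-u$ has compact support, and $(u_s-u)/s\to Xu$ in $L^2$. Testing the equation with $u_{\pm s}-u$ gives
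$$s^{-1}\big(\mathcal E(u,u_s)-\mathcal E(u_{-s},u)\big)\to2\int(f+\lambda^2u)Xu.$$

Use affine coordinates on a cell and put $a=\sqrt{\det g}\,g^{-1}$. After the change of variables $\Phi_s$ in the second term, the contribution of this cell to $\mathcal E(u,u_s)-\mathcal E(u_{-s},u)$ is
$$\int(M_s\partial u)\cdot\big((\partial u)\circ\Phi_s\big)\,dx,\qquad M_s=D\Phi_s\,a-(\det D\Phi_s)(a\circ\Phi_s)(D\Phi_s)^{-T}.$$
The maps $(\Phi_s-\mathrm{id})/s$ are uniformly Lipschitz and tend uniformly to $X$, so $(D\Phi_s-I)/s\to DX$ weak-$*$ in $L^\infty$. The quotients $(a\circ\Phi_s-a)/s$ are bounded and tend to $Xa$ in $L^2$. Therefore
$$M_s/s\to DX\,a+a\,DX^T-(\operatorname{tr}DX)a-Xa\qquad\text{weak-$*$ in }L^\infty.$$
Since $(\partial u)\circ\Phi_s\to\partial u$ in $L^2$, we may pass to the limit, and obtain
$$\int(f+\lambda^2u)Xu=\int\Big(S_X(\nabla u)-\frac12(\dv X)|\nabla u|^2\Big).$$
By tangency, $\int uXu=-\frac12\int(\dv X)u^2$. It remains to add the equation tested with $qu/2$.
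\end{proof}

\section{An almost convex function on a simplex}\label{s:psi}

Let $Q$ be a cell of a Riemannian complex $K$, with vertex set $V$ and barycentric coordinates $t_v$, $v\in V$. We identify faces with subsets of $V$. In this section $Q$ carries a \emph{constant} metric $\fg$, which ranges over a compact convex set of metrics containing all the values $g(x)$, $x\in Q$. All constants are uniform in $\fg$ and in $0<\delta\leq1$, and the same constants are used for all cells.

For $\emptyset\neq F\subsetneq V$, let $r_F$ be the distance to the affine span of $F$, and let $\pi_F$ be the orthogonal projection onto the vectors normal to $F$. Put
$$\rho_F=(r_F^2+\delta^2)^{1/2},\qquad\rho_\emptyset=1.$$
The function $r_F^2$ is a positive definite quadratic form in $(t_v)_{v\notin F}$, with coefficients smooth in $\fg$. Hence there is $A\geq2$ such that on $Q$, for all $F\subsetneq V$,
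\begin{equation}\label{e:compare}
A^{-1}\rho_F\leq\delta+\sum_{v\notin F}t_v\leq A\rho_F.
\end{equation}
For $F\neq\emptyset$ we also have
\begin{equation}\label{e:rho}
|\partial_\fg^\beta\partial_x^\alpha\rho_F|\leq C_{\alpha\beta}\rho_F^{1-|\alpha|},\qquad\nabla^2\rho_F(\xi,\xi)\geq\delta^2\rho_F^{-3}|\pi_F\xi|^2.
\end{equation}

Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let $\e=1/(4A^2)$. With a large constant $M\geq1$ to be chosen, define
\begin{equation}\label{e:psi}
\psi_F=\rho_F\prod_{v\in F}\chi\Big(\frac{\rho_F}{\e\rho_{F\setminus v}}\Big),\qquad\psi=\sum_{\emptyset\neq F\subsetneq V}M^{n-|F|}\psi_F.
\end{equation}
We say that $F\subsetneq V$ is \emph{full} at $x\in Q$ if $\rho_F<\e\rho_{F\setminus v}$ at $x$ for every $v\in F$. The empty face is always full. If $F\neq\emptyset$ is full at $x$, then $\psi_F=\rho_F$ near $x$. Set
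$$B(\xi)=B(x,\xi)=\sum_{G\neq\emptyset\text{ full at }x}\delta^2\rho_G^{-3}|\pi_G\xi|^2.$$

\begin{lemma}\label{l:psi}
There are $M$, $C$ and $\delta_0>0$ such that the following hold on $Q$ for $\delta\leq\delta_0$.
\begin{enumerate}
\item[(a)] $|\partial_\fg^\beta\partial_x^\alpha\psi|\leq C\delta^{1-|\alpha|}$ for $|\alpha|=1,2$ and $|\beta|\leq1$.
\item[(b)] At each point of a proper face $H$, the vector $\nabla\psi$ is tangent to $H$. Moreover, $\nabla\psi$ and $\Delta\psi$ at this point depend on $(Q,\fg)$ only through $H$ and $\fg|_H$.
\item[(c)] If $t_v\leq2\delta$, then $|dt_v(\xi)|^2\leq C\delta B(\xi)$.
\item[(d)] We have
$$\nabla^2\psi(\xi,\xi)\geq\tfrac12B(\xi)-C|\xi|^2,\qquad|d(\Delta\psi)(\xi)|\leq C\delta^{-3/2}B(\xi)^{1/2}+C|\xi|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A factor in \eqref{e:psi} has nonzero derivatives only where $\rho_F$ and $\rho_{F\setminus v}$ are comparable. So \eqref{e:rho} gives
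\begin{equation}\label{e:psiF}
|\partial_\fg^\beta\partial_x^\alpha\psi_F|\leq C_{\alpha\beta}\rho_F^{1-|\alpha|},
\end{equation}
and $\rho_F\geq\delta$.

(b) Let $x\in H$. If $v\in F\setminus H$, then $t_v(x)=0$, and \eqref{e:compare} gives $\rho_F/\rho_{F\setminus v}\geq A^{-2}=4\e$ at $x$. Thus $\psi_F$ vanishes near $x$ unless $F\subset H$. Write nearby points as $y+z$, with $y$ in the affine span of $H$ and $z$ normal to $H$. For $\emptyset\neq F\subset H$ we have $r_F(y+z)^2=r_F(y)^2+|z|^2$. Hence $\psi=\Psi_H(y,|z|^2)$ near $x$, where $\Psi_H(y,s)$ is smooth and is determined by $H$ and $\fg|_H$. At $z=0$,
$$\nabla\psi=\nabla_y\Psi_H,\qquad\Delta\psi=\Delta_y\Psi_H+2(n-\dim H)\partial_s\Psi_H.$$

(c) If a face $F$ is not full at $x$, then $\rho_{F\setminus v}\leq\rho_F/\e$ for some $v\in F$. Removing vertices one at a time, we find that at each point
\begin{equation}\label{e:descent}
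\text{every $F\subsetneq V$ contains a full face $G$ with }\rho_G\leq\e^{-n}\rho_F.
\end{equation}
If $t_v\leq2\delta$, apply this to $F=V\setminus v$. We get a full $G$ with $v\notin G$ and $\rho_G\leq C\delta$. For $\delta_0$ small, $G\neq\emptyset$. Since $t_v$ vanishes on $G$,
$$|dt_v(\xi)|^2\leq C|\pi_G\xi|^2\leq C\delta B(\xi).$$

(d) Fix $x\in Q$. Suppose that $F$ is not full at $x$ and that $\psi_F$ does not vanish identically near $x$. Then $\rho_F\leq2\e\rho_{F\setminus v}$ at $x$ for all $v\in F$, and the set
$$J=\{v\in F:\rho_F\geq\e\rho_{F\setminus v}\text{ at }x\}$$
is not empty. By \eqref{e:compare}, $t_v\leq C\rho_F$ for $v\in J$, and therefore $\rho_{F\setminus J}\leq C\rho_F$. By \eqref{e:descent} there is a full face $G=G(F)\subset F\setminus J$ with $\rho_G\leq C\rho_F$. If $G=\emptyset$, then $\rho_F\geq c$, and by \eqref{e:psiF} the derivatives of $\psi_F$ at $x$ are bounded.

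Suppose that $G\neq\emptyset$. Let $z$ be the displacement from the affine span of $G$, orthogonal to $G$, and let $Z=(z,\delta)$, so that $|Z|=\rho_G$. Near $x$, the factors in \eqref{e:psi} with $v\notin J$ equal $1$. The faces $F$ and $F\setminus v$, $v\in J$, all contain $G$. Each of $\rho_F$ and $\rho_{F\setminus v}$, $v\in J$, is therefore the length of an orthogonal projection of $Z$, and at $x$ this length is at least $c|Z|$. It follows that
$$\psi_F=\Psi(Z)\text{ near }x,\qquad|\partial_Z^\alpha\Psi|\leq C_\alpha|Z|^{1-|\alpha|},$$
where $\Psi$ is homogeneous of degree one in $Z$. By Euler's identity, $Z$ lies in the kernel of the Hessian of $\Psi$. So if $W^\perp$ is the part of a vector $W$ orthogonal to $Z$,
$$|\nabla_Z^2\Psi(W,W)|\leq C|Z|^{-1}|W^\perp|^2=C\,(\nabla_Z^2|Z|)(W,W).$$
Take $W=(\pi_G\xi,0)$. Using also that $\psi_F$ depends only on $z$ near $x$, we obtain
\begin{equation}\label{e:absorb}
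|\nabla^2\psi_F(\xi,\xi)|\leq C_1\nabla^2\rho_G(\xi,\xi),\qquad|d(\Delta\psi_F)(\xi)|\leq C\rho_G^{-2}|\pi_G\xi|,
\end{equation}
where $C_1$ does not depend on $M$.

Since $|G(F)|<|F|$, the coefficient of $\psi_F$ in $\psi$ is at most $M^{-1}$ times that of $\psi_{G(F)}$. There are fewer than $2^{n+1}$ faces, so for $M\geq2^{n+2}C_1$,
$$\nabla^2\psi(\xi,\xi)\geq\frac12\sum_{G\neq\emptyset\text{ full at }x}M^{n-|G|}\nabla^2\rho_G(\xi,\xi)-C|\xi|^2.$$
By \eqref{e:rho}, this gives the first inequality in (d). The second bound in \eqref{e:absorb} also holds for full $F$, with $G=F$. Since $\rho_G^{-2}\leq\delta^{-3/2}\cdot\delta\rho_G^{-3/2}$, summing it over $F$ gives the second inequality.
\end{proof}

\section{Estimates on curved complexes}\label{s:curved}

We return to the Lipschitz metric $g$. On each cell, define
$$X(x)=\nabla_\fg\psi(x;\fg)\big|_{\fg=g(x)},\qquad q(x)=\Delta_\fg\psi(x;\fg)\big|_{\fg=g(x)},$$
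where the derivatives are taken before substituting $\fg=g(x)$. From now on $B(x,\xi)$ is also evaluated at $\fg=g(x)$. The metrics of different cells agree on common faces, so by Lemma \ref{l:psi}(b), $X$ is admissible and $q$ is Lipschitz on $K$.

By Lemma \ref{l:psi}(a), the dependence of $\fg$ on $x$ contributes $O(1)$ to the derivative of $X$ and $O(\delta^{-1})$ to that of $q$. Together with Lemma \ref{l:psi}(d), this shows that almost everywhere
\begin{equation}\label{e:Xq}
\begin{gathered}
|X|+\delta|q|+|q-\dv X|\leq C,\qquad S_X(\xi)\geq\tfrac12B(\xi)-C|\xi|^2,\\
|\la\nabla q,\xi\ra|\leq C\delta^{-3/2}B(\xi)^{1/2}+C\delta^{-1}|\xi|.
\end{gathered}
\end{equation}
The form $B$ controls enough derivatives to give a trace inequality. We may assume that $2(n+1)\delta_0<1$.

\begin{lemma}\label{l:trace}
For $\delta\leq\delta_0$ and real $u\in H^1(K)$,
$$\|\gamma u\|^2\leq C\delta^{-1}\|u\|^2+C\delta^2\int B(\nabla u).$$
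\end{lemma}

\begin{proof}
We work on one cell $Q$. For $J\subsetneq V$ the vectors $\nabla t_v$, $v\in J$, are linearly independent. Let $Y_J$ be the vector field in their span with $dt_v(Y_J)=-1$ for all $v\in J$. It is Lipschitz, and $Y_\emptyset=0$. With $\beta_v=\chi(t_v/\delta)$, put
$$Y=\sum_{J\subsetneq V}\Big(\prod_{v\in J}\beta_v\prod_{v\notin J}(1-\beta_v)\Big)Y_J.$$
The coefficients sum to one, because $\prod_{v\in V}\beta_v=0$. On the face $t_v=0$, only sets $J$ containing $v$ contribute, so $dt_v(Y)=-1$ there. Hence $\la Y,\nu\ra\geq c$ on $\partial Q$. Also $|\dv Y|\leq C/\delta$, and by Lemma \ref{l:psi}(c),
$$|Yu|\leq C\sum_{v:\,t_v\leq2\delta}|dt_v(\nabla u)|\leq C\big(\delta B(\nabla u)\big)^{1/2}.$$
The lemma follows from the divergence theorem for $u^2Y$ and the inequality $2|uYu|\leq\delta^{-1}u^2+\delta|Yu|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general} for $\sigma=1/3$]
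Let $u\in D(L)$ be real with $N(u)=1$, and let $f=(L-\lambda^2)u$. Then $\|f\|\leq\lambda w$ and $\|\nabla u\|\leq\lambda$. Choose
$$\delta=\delta_0(\lambda^2w)^{-1/3},$$
so that $\delta_0/\lambda\leq\delta\leq\delta_0$. Let $I=\int B(\nabla u)$. Inserting \eqref{e:Xq} in \eqref{e:identity}, with $U=K$, gives
$$I\leq C\big(\lambda w(\lambda+\delta^{-1})+\lambda^2+\lambda\delta^{-1}+\delta^{-3/2}I^{1/2}\big)\leq C\big(\delta^{-3}+\delta^{-3/2}I^{1/2}\big).$$
Thus $I\leq C\delta^{-3}$. By Lemma \ref{l:trace}, $\|\gamma u\|^2\leq C\delta^{-1}\leq C\lambda^{2/3}w^{1/3}$.
\end{proof}

\section{Cones and the completion of the proof}\label{s:flat}

We first bound the energy near a vertex. For eigenfunctions of convex planar domains, an estimate of this kind is proved in \cite[Theorem 1]{CT} at the scales $\lambda^{-\theta}$, $\theta<1$.

\begin{lemma}\label{l:vertex}
Let $p$ be a vertex of a Riemannian complex, and let $U$ be a neighborhood of $p$ contained in its open star. Put $r(x)=|x-p|_{g(x)}$. If $\lambda\geq1$ and $(L-\lambda^2)u=f$ in $U$, then
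$$\int_{U\cap\{r\leq R\}}e(u)\leq CR\int_U\big(e(u)+\lambda^{-2}|f|^2\big),\qquad R\geq\lambda^{-1}.$$
\end{lemma}

\begin{proof}
We may assume that $u$ is real, that the integral on the right equals $1$, and that $R$ is small. Fix a Lipschitz function $0\leq\zeta\leq1$, compactly supported in $U$ and equal to $1$ near $p$. For $\lambda^{-1}\leq\delta\leq1$, let $\rho=(r^2+\delta^2)^{1/2}$ and
$$X=\zeta\,\frac{x-p}\rho,\qquad q=\zeta\Big(\frac{n-1}\rho+\frac{\delta^2}{\rho^3}\Big),\qquad\omega=\zeta\,\frac{\delta^2}{\rho^3}.$$
Every face that meets $U$ contains $p$, so $X$ is admissible and $q,\omega$ are Lipschitz. Apart from the factor $\zeta$, the objects $X$ and $q$ come from $\rho_{\{p\}}$ by freezing coefficients as in Section \ref{s:curved}. By \eqref{e:rho},
$$S_X(\xi)\geq(\omega-C)|\xi|^2,\qquad|X|+\delta|q|+|q-\dv X|\leq C.$$

Since $\nabla\rho=(x-p)/\rho+O(\rho)$, we have $\nabla q=Y+O(\rho^{-1})$, where
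$$Y=-\zeta\big((n-1)\rho^{-3}+3\delta^2\rho^{-5}\big)(x-p).$$
The field $Y$ is admissible, so $\int uYu=-\frac12\int(\dv Y)u^2$. Also $|\dv Y|\leq C\delta^{-2}\omega+C$. Therefore \eqref{e:identity} gives
$$\int\omega|\nabla u|^2\leq C\lambda^2+C\delta^{-2}\int\omega u^2.$$
Testing the equation with $\omega u$, and using $|\nabla\omega|\leq C\delta^{-1}\omega+C$, gives
$$\lambda^2\int\omega u^2\leq2\int\omega|\nabla u|^2+C\delta^{-2}\int\omega u^2+C\lambda^2.$$
If $\delta=C_0R$ with $C_0$ large, then $\delta^{-2}\leq C_0^{-2}\lambda^2$, and these two inequalities imply $\int\omega e(u)\leq C$. Finally, $\omega\geq c/R$ on $\{r\leq R\}$.
\end{proof}

\begin{lemma}\label{l:model}
On each model $\R^m\times\mathcal C$ there is $C$ such that
\begin{equation}\label{e:model}
\|\gamma u\|\leq C(\lambda w)^{1/4}N(u),\qquad u\in D(L),\quad0<w\leq\lambda.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Products.} We first show that \eqref{e:model} for $\mathcal C$ implies \eqref{e:model} for $\R^m\times\mathcal C$. We claim that on $\mathcal C$, for every $E\in\R$ and $\mu>0$,
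\begin{equation}\label{e:allE}
\|\gamma u\|\leq C\mu^{1/4}\big(\|u\|+\mu^{-1}\|(L-E)u\|\big).
\end{equation}
For $E\geq\mu$ this is \eqref{e:model} with $\lambda=\sqrt E$ and $w=\mu/\lambda$. For $E<\mu$ we have $\|\nabla u\|^2\leq\mu\|u\|^2+\|(L-E)u\|\|u\|$, and \eqref{e:allE} follows from $\|\gamma u\|^2\leq C\|u\|\|\nabla u\|$. On the product, take the Fourier transform in $\R^m$, with dual variable $\eta$. Apply \eqref{e:allE} with $E=\lambda^2-|\eta|^2$ and $\mu=\lambda w$, then square and integrate in $\eta$.

It remains to prove \eqref{e:model} for cones. We use induction on $k=\dim\mathcal C$. Let $u$ be real with $N(u)=1$, and put $f=(L-\lambda^2)u$.

\emph{The case $k=1$.} Here $\mathcal C$ is a finite union of half lines and $\Sigma$ is the apex. On each half line $-u''-\lambda^2u=f$, so
$$u'(0)^2+\lambda^2u(0)^2=2\int_0^\infty fu'\leq2\lambda^2w.$$
Hence $u(0)^2\leq2w\leq2(\lambda w)^{1/2}$.

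\emph{The case $k\geq2$.} The estimate is invariant under dilation, so we may take $w=1\leq\lambda$. Let $r$ be the distance to the apex. The compact set $\Sigma\cap\{1\leq r\leq2\}$ is covered by finitely many open subsets of $\{1/2<r<4\}$, each isometric to an open subset of a model $\R^m\times\mathcal C'$ with $\dim\mathcal C'<k$. By induction and the first step, \eqref{e:model} holds on these models. Dilate the cover and a subordinate partition of unity by a factor $R$. The cutoffs then have gradient $O(R^{-1})$, so Lemma \ref{l:cutoff} gives, for any $w'$ with $R^{-1}\leq w'\leq\lambda$,
\begin{equation}\label{e:shell}
\int_{\Sigma\cap\{R\leq r\leq2R\}}|\gamma u|^2\leq C(\lambda w')^{1/2}\int_{R/2<r<4R}\big(e(u)+(\lambda w')^{-2}f^2\big).
\end{equation}

We sum over dyadic $R$. For $R\geq1$ take $w'=1$. The shells have bounded overlap, so their total contribution is at most $C\lambda^{1/2}$. For $\lambda^{-1}\leq R<1$ take $w'=R^{-1}$. By Lemma \ref{l:vertex}, applied to a truncation of $\mathcal C$, the right side of \eqref{e:shell} is at most
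$$C(\lambda/R)^{1/2}(R+R^2)\leq C\lambda^{1/2}R^{1/2},$$
and these terms also sum to at most $C\lambda^{1/2}$. The remaining part of $\Sigma$ lies in $\{r\leq2/\lambda\}$. Applying \eqref{e:elem} to $\chi(\lambda r/2)u$ and then using Lemma \ref{l:vertex}, we bound its contribution by
$$C\lambda\int_{r\leq4/\lambda}e(u)\leq C.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general} for $\sigma=1/4$]
Cover $\Sigma$ by finitely many open sets isometric to open subsets of models, and fix a subordinate partition of unity. Since $w\geq1$, Lemmas \ref{l:model} and \ref{l:cutoff} apply to each piece. Together with \eqref{e:grad}, they give \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:face}(a)]
The domain is a curvilinear polyhedron. Indeed, segments divide a corner $p$ into angles smaller than $\pi$, and an angle bounded by arcs $c_1,c_2$ starting at $p$ is parametrized near $p$ by $(t_1,t_2)\mapsto c_1(t_1)+c_2(t_2)-p$. In particular, Lemma \ref{l:vertex} applies at both ends of $\Gamma$.

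Let $u=\Pi_\lambda u$ with $\|u\|=1$, and let $r$ be the distance to one end of $\Gamma$. The angle there is neither $0$ nor $2\pi$. So for small $R$, the set $\Gamma\cap\{R\leq r\leq2R\}$ is covered by a bounded number of disks of radius $cR$, in whose doubles $\Omega$ coincides with a half plane. The half plane is a model, so \eqref{e:shell} holds with $\Gamma$ in place of $\Sigma$. Summing as above bounds the integral of $|\gamma u|^2$ over the part of $\Gamma$ near its ends by $C\lambda^{1/2}$. On the rest of $\Gamma$ we use Lemmas \ref{l:model} and \ref{l:cutoff} with $w=1$.
\end{proof}

\section{Regularity for the wave equation}\label{s:wave}

Functions are now complex valued, and $\Omega$ is as in Theorem \ref{t:cluster}.

\begin{lemma}\label{l:resolvent}
Let $\tau\in\R$, $z=(\tau-i)^2$ and $\lambda=1+|\tau|$. For $\varphi\in L^2(\partial\Omega)$, the function $v=(L-z)^{-1}\gamma^*\varphi$ satisfies
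\begin{equation}\label{e:resolvent}
\|\gamma v\|\leq C\lambda^{2\sigma-1}\|\varphi\|,\qquad\lambda\|v\|+\|\nabla v\|\leq C\lambda^\sigma\|\varphi\|.
\end{equation}
If $\Omega$ is Lipschitz, then also $\|\gamma v\|_{H^1(\partial\Omega)}\leq C\lambda^{2\sigma}\|\varphi\|$.
\end{lemma}

\begin{proof}
By Corollary \ref{c:domain},
$$\|\gamma1_{[\lambda-w,\lambda+w]}(\sqrt L)\|^2\leq C\lambda^{2\sigma}w^{1-2\sigma},\qquad1\leq w\leq\lambda.$$
For $s\geq0$, the quantity $|s^2-z|$ is comparable to $(1+|s-\lambda|)(s+\lambda)$. Decompose the spectrum of $\sqrt L$ dyadically in $|s-\lambda|$. Where $|s-\lambda|>\lambda/2$ we have $|s^2-z|\geq c(s^2+\lambda^2)$, and there we use the bound $\|\gamma(L+\lambda^2)^{-1/2}\|^2\leq C/\lambda$, which follows from \eqref{e:elem}. By orthogonality,
$$\big\|\gamma|L-z|^{-1/2}\big\|^2\leq C\sum_{\substack{1\leq w\leq\lambda\\ w\text{ dyadic}}}\frac{\lambda^{2\sigma}w^{1-2\sigma}}{\lambda w}+\frac C\lambda\leq C\lambda^{2\sigma-1}.$$
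This estimate, its adjoint, and $\|(L+\lambda^2)^{1/2}|L-z|^{-1/2}\|\leq C\lambda^{1/2}$ give \eqref{e:resolvent}.

For the last claim we use a classical fact about Lipschitz domains (see \cite[Theorem 4.24]{Mc} and \cite[Lemma 2.2]{CSGS}). If $v\in H^1(\Omega)$, $\Delta v\in L^2(\Omega)$ and $\partial_\nu v\in L^2(\partial\Omega)$, then $\gamma v\in H^1(\partial\Omega)$, and for every smooth real vector field $W$ the Rellich identity holds:
\begin{multline*}
\int_{\partial\Omega}\Big(\la W,\nu\ra(|\nabla v|^2-\tau^2|v|^2)-2\Real\big(\overline{Wv}\,\partial_\nu v\big)\Big)\\
=\int_\Omega\Big((\dv W)(|\nabla v|^2-\tau^2|v|^2)-2S_W(\nabla v)-2\Real\big(\overline{Wv}\,(\Delta+\tau^2)v\big)\Big).
\end{multline*}
Choose $W$ with $\la W,\nu\ra\geq c>0$ almost everywhere. Our $v$ has $\partial_\nu v=\varphi$ and $(\Delta+\tau^2)v=(1+2i\tau)v$. Hence
$$\|\nabla v\|_{L^2(\partial\Omega)}^2\leq C\big(\|\varphi\|^2+\lambda^2\|\gamma v\|^2+\|\nabla v\|^2+\lambda^2\|v\|^2\big)\leq C\lambda^{4\sigma}\|\varphi\|^2.\qedhere$$
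\end{proof}

\begin{proof}[Proof of Theorem \ref{t:wave}]
The weak form of \eqref{e:wave} is $\partial_t^2u+Lu=\gamma^*\varphi$, so
\begin{equation}\label{e:duhamel}
(\partial_t\pm i\sqrt L)u(t)=\int_0^te^{\pm i(t-s)\sqrt L}\gamma^*\varphi(s)\,ds.
\end{equation}
By interpolation, $D((1+L)^{s/2})=H^s(\Omega)$ for $0\leq s\leq1$. Since $\sigma<1/2$, the dual of $H^\sigma(\Omega)$ is $H^{-\sigma}(\Omega)$.

Take a Schwartz function $\eta$ with $\eta\geq1$ on $[0,T]$ and $\hat\eta$ supported in $[-1,1]$. Plancherel's theorem in $t$ and Theorem \ref{t:cluster} give
$$\int_0^T\|\gamma e^{\pm it\sqrt L}v\|^2dt\leq C\int(1+|\tau|)^{2\sigma}\|\hat\eta(\tau\mp\sqrt L)v\|^2d\tau\leq C\|v\|_{H^\sigma}^2.$$
By duality, the integral of $e^{\mp is\sqrt L}\gamma^*\varphi(s)$ over any interval $I\subset[0,T]$ has $H^{-\sigma}$ norm at most $C\|\varphi\|_{L^2(I\times\partial\Omega)}$. By \eqref{e:duhamel}, $\partial_tu$ and $\sqrt Lu$ are continuous with values in $H^{-\sigma}$, with norms at most $C\|\varphi\|$. The same is then true of $u=\int_0^t\partial_tu$, and \eqref{e:interior} follows.

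Next, extend $\varphi$ by zero outside $(0,T)$, and extend $u$ accordingly. The Fourier transform in $t$ of $e^{-t}u$ is $(L-(\tau-i)^2)^{-1}\gamma^*$ applied to that of $e^{-t}\varphi$. In the notation of Lemma \ref{l:resolvent}, interpolation gives
$$\lambda^{1-2\sigma}\|\gamma v\|+\|\gamma v\|_{H^{1-2\sigma}(\partial\Omega)}\leq C\|\varphi\|,$$
uniformly in $\tau$. Plancherel's theorem now yields \eqref{e:boundary}.
\end{proof}

\section{Optimality of the powers $1/3$ and $1/4$}\label{s:optimal}

\subsection{A curved edge}

For $n=2$, the disk shows that $1/3$ is optimal in Theorem \ref{t:cluster}; see \cite{BHT}. For $n\geq3$ this follows from Theorem \ref{t:face}(b), which we now prove. Taking a product with a cube reduces the proof to $n=3$. Let
$$\Omega=\{x\in\R^3:|x|<1,\ x_3>1/2\},\qquad\Gamma=\partial\Omega\cap\{x_3=1/2\}.$$
In cylindrical coordinates $(s,\theta,x_3)$, the cross section $D$ of $\Omega$ has a corner at $(s_0,1/2)$, where $s_0=\sqrt3/2$. Let $d$ be the distance to this corner. On $D$ we have $0<x_3-1/2<\sqrt3(s_0-s)$. Therefore $s^{-2}-s_0^{-2}\geq cd$ on $D$, and near the corner $s^{-2}-s_0^{-2}\leq Cd$.

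Let $\lambda_m^2$ be the lowest Neumann eigenvalue among functions of the form $e^{im\theta}v(s,x_3)$. It is the minimum of
$$\int_D\big(|\nabla v|^2+m^2s^{-2}|v|^2\big)s\,ds\,dx_3\quad\text{subject to}\quad\int_D|v|^2s\,ds\,dx_3=1,$$
and there is a minimizer $v_m\geq0$. Put $\delta=m^{-2/3}$. The trial function $\chi(d/\delta)$ shows that
$$0\leq\lambda_m^2-m^2s_0^{-2}\leq C(\delta^{-2}+m^2\delta)\leq C\delta^{-2}.$$
It follows that $\int_Dd\,v_m^2\,s\,ds\,dx_3\leq C\delta$. So for a fixed large $R$, half the mass of $v_m$ lies in $\{d\leq R\delta\}$, and the supremum of $v_m$ on this set is at least $c/\delta$.

The function $v_m$ solves $\dv(s\nabla v_m)=s(m^2s^{-2}-\lambda_m^2)v_m$ with the Neumann condition. The potential is $O(\delta^{-2})$ where $d=O(\delta)$. Flatten the corner by a fixed bi-Lipschitz map, reflect evenly, and dilate by $\delta^{-1}$. This produces a nonnegative solution of a uniformly elliptic equation in divergence form, with uniformly bounded coefficients, on a disk of any fixed size. By Harnack's inequality \cite[Theorem 8.20]{GT}, its supremum and infimum on the concentric disk of one quarter the radius are comparable. Thus $v_m\geq c/\delta$ on $\{d\leq R\delta\}$. The normalized eigenfunctions $u_m=(2\pi)^{-1/2}e^{im\theta}v_m$ therefore satisfy
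$$\|u_m\|_{L^2(\Gamma)}^2\geq c\delta^{-1}\geq c\lambda_m^{2/3}.$$

\subsection{Polyhedra}

Near a suitable boundary point, any polyhedron coincides with a half space, say $\{x_n>0\}$. Let $0\neq\phi\in C_c^\infty(\R^{n-1})$ have small support, and put
$$u=e^{i\lambda x_1}\phi(x')\chi(\lambda^{1/2}x_n).$$
For large $\lambda$ we have $u\in D(L)$, $\|(L-\lambda^2)u\|\leq C\lambda\|u\|$ and $\|\gamma u\|\geq c\lambda^{1/4}\|u\|$. The pieces $u_j=1_{[j-1,j)}(\sqrt L)u$ satisfy $\sum_j(1+|j-\lambda|)^2\|u_j\|^2\leq C\|u\|^2$. If Theorem \ref{t:cluster} held with a power $0\leq s<1/4$, the Cauchy--Schwarz inequality would give
$$\|\gamma u\|^2\leq C\sum_{j\geq1}\frac{j^{2s}}{(1+|j-\lambda|)^2}\,\|u\|^2\leq C\lambda^{2s}\|u\|^2,$$
which is a contradiction.

\subsection{Waves}

Suppose that \eqref{e:interior} or \eqref{e:boundary} holds with some $0\leq s<\sigma$ in place of $\sigma$. We show that Theorem \ref{t:cluster} then holds with the power $s$, so that the examples above apply.

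Take $\varphi=\phi(t)e^{i\lambda t}\varphi_0$, where $\varphi_0\in L^2(\partial\Omega)$ and $\phi\geq0$ is a nonzero smooth function supported in $(0,\min(T,1))$. Let $v=(\partial_t+i\sqrt L)u(T)$. Since $|\hat\phi|\geq c$ on $[-1,1]$, formula \eqref{e:duhamel} gives
$$\|\Pi_\lambda\gamma^*\varphi_0\|\leq C\|\Pi_\lambda v\|.$$
The improved \eqref{e:interior} bounds the right side by $C\lambda^s\|\varphi_0\|$. So does the improved \eqref{e:boundary}, because by the energy identity
$$\|v\|^2\leq-4\Real\int_0^T\la\partial_t\varphi,\gamma u\ra\,dt\leq C\lambda^{2s}\|\varphi_0\|\,\|\gamma u\|_{H^{1-2s}((0,T)\times\partial\Omega)}.$$
In either case $\|\gamma\Pi_\lambda\|=\|\Pi_\lambda\gamma^*\|\leq C\lambda^s$.

\section{Application to Robin--Neumann gaps}\label{s:robin}

To prove Theorem \ref{t:robin}, we follow \cite{RWY} and integrate the derivative of the eigenvalue along the path $ta$, $0\leq t\leq1$. If $c$ is small, \eqref{e:elem} gives
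$$\int_{\partial\Omega}|a||\gamma u|^2\leq\tfrac14\big(\|\nabla u\|^2+\lambda_j^2\|u\|^2\big),\qquad u\in H^1(\Omega).$$
By the min-max principle, $\frac12\lambda_j^2\leq E_j(ta)\leq\frac32\lambda_j^2$.

Let $u$ be a normalized eigenfunction for $E_j(ta)=\tau^2$, and let $z=(\tau-i)^2$. Then
$$u=(L-z)^{-1}\big((1+2i\tau)u-t\gamma^*(a\gamma u)\big).$$
The adjoint of the second estimate in \eqref{e:resolvent} gives $\|\gamma(L-z)^{-1}\|\leq C\lambda_j^{\sigma-1}$. Combined with the first estimate, this yields
$$\|\gamma u\|\leq C\lambda_j^\sigma+C\lambda_j^{2\sigma-1}\|a\|_{L^\infty}\|\gamma u\|.$$
For small $c$ the last term is absorbed, so $\|\gamma u\|\leq C\lambda_j^\sigma$ uniformly in $t$.

The Robin forms are an analytic family of type (B) with compact resolvent. By \cite[Chapter VII, \S4]{Ka}, the function $t\mapsto E_j(ta)$ is continuous and piecewise analytic, and off a finite set its derivative is $\int_{\partial\Omega}a|\gamma u|^2$ for a normalized eigenfunction $u$. This derivative is at most $C\|a\|_{L^\infty}\lambda_j^{2\sigma}$ in absolute value. Integrating over $0\leq t\leq1$ proves Theorem \ref{t:robin}.

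\end{document}
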